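# Bose glasses in disordered lattices of any dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Repulsive bosons in a random potential are expected to form a Bose glass, an insulator without an energy gap. We prove that this phase exists in the Bose-Hubbard model in every dimension, at finite repulsion and positive density, down to zero temperature. It occurs at small hopping, at low density for arbitrarily weak disorder and, when the disorder distribution has soft edges, all around the Mott lobes. The proofs rest on a resolvent inequality for the interacting Green function.

**Contents**

1. Introduction
2. How to localize an interacting gas
3. Dilute regime
4. Strongly interacting regime
5. Conclusions

## 1 Introduction

A quantum fluid can lose its ability to flow for two different reasons. Scattering from a random potential localizes a single particle (Anderson, 1958), while repulsion pins many particles to the sites of a perfect lattice and produces a Mott insulator. When both mechanisms act on bosons, a further state is expected (Giamarchi and Schulz, 1988; Fisher et al., 1989). This *Bose glass* has no long-range coherence and no superfluid stiffness, yet it is gapless and compressible.

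Ultracold atoms have brought this state within experimental reach (Fallani et al., 2007; Pasienski et al., 2010; Yu et al., 2024). The review of Fallani, Fort and Inguscio (2008) describes the expected picture: a glassy phase in the weakly interacting gas, and a Bose glass that surrounds the Mott lobes and replaces them at strong disorder. The lattice phase diagram was later supported by simulations and by the "theorem of inclusions" (Pollet et al., 2009; Gurarie et al., 2009). The latter is a rare-region argument which assumes, on physical grounds, that the critical surface depends continuously and generically on the disorder distribution.

Mathematical results are more limited. In one dimension, Seiringer and Warzel (2016) proved decay of correlations and absence of superfluidity for impenetrable bosons, through the mapping to free fermions. Other one-dimensional systems were treated by Könenberg et al. (2015), Mastropietro (2015) and Elgart and Klein (2026). In higher dimensions, Klein and Perez (1992) proved ground-state localization for disordered quantum rotators, which have no random chemical potential, and Boccato et al. (2026) studied condensation among random obstacles. To our knowledge, a Bose glass has not been proved to exist in the Bose-Hubbard model at finite repulsion, or for hard-core bosons above one dimension.

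In this paper we prove its existence at finite repulsion, in any dimension and in three situations:

- at low density, for any strength of hopping, repulsion and disorder (Theorem 2);
- at small hopping, with a positive lower bound on the compressibility (Theorem 3);
- along the entire boundary of the Mott region, if the disorder distribution has soft edges, which excludes a direct Mott-superfluid transition (Theorem 4).

The main tool is an inequality that replaces the one-particle resolvent identity (Theorem 1). Its closest predecessor is the work of Heeney, Lis, Ryan and Ueltschi (2026). They used switching in a dimer model to extend the inequality of Simon (1980) and Lieb (1980) to the spin-1/2 XY model, that is, to hard-core bosons, and applied it at positive temperature. Our inequality also comes from switching, but it allows unbounded occupation numbers and compares arbitrary hopping amplitudes and potentials. We develop the method in Sec. 2 and apply it in Secs. 3 and 4.

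## 2 How to localize an interacting gas

### 2.1 The Bose-Hubbard model

On a finite set of sites $\Lambda$ we consider

$$
H=\sum_{x,y}h_{xy}\,b_x^\dagger b_y+\frac U2\sum_x n_x(n_x-1),\qquad U>0. \tag{1}
$$

In the lattice model, $\Lambda$ is the periodic cube $\mathbb T_L=\{-L,\dots,L\}^d$ of radius $L$, with maximum-norm distance $|x-y|$. We take $h_{xx}=\epsilon_x-\mu$, and $h_{xy}=-J<0$ for nearest neighbors.

The energies $\epsilon_x$ are independent, with a common probability density $f$ supported in $I=[-\Delta/2,\Delta/2]$. We assume that $f$ has finite total variation $V$ and a positive lower bound on each closed interval inside $(-\Delta/2,\Delta/2)$. The usual box distribution is included.

At temperature $T=1/\beta$, with $Z=\operatorname{Tr}e^{-\beta H}$, the Green functions are

$$
\mathcal G(x,y;t)=\frac1Z\operatorname{Tr}\big[e^{-(\beta-t)H}b_x\,e^{-tH}b_y^\dagger\big],\qquad G(x,y)=\int_0^\beta\mathcal G(x,y;t)\,dt. \tag{2}
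$$

We extend $\mathcal G$ periodically from $0\le t<\beta$. For real symmetric $h$, both are real positive semidefinite matrices.

The phases are distinguished by three observables:

- The *one-body density matrix* is $\gamma(x,y)=\langle b_y^\dagger b_x\rangle=\mathcal G(x,y;0)-\delta_{xy}$.
- The *superfluid stiffness* is $\Upsilon_L=(2L+1)^{2-d}F''(0)$, where $F(\theta)=-T\log Z$ is computed with a phase twist $\theta$ in one boundary condition.
- The *charge gap* $E_g$ is the difference between the two smallest of the energies $E_N$, where $E_N$ is the lowest eigenvalue of $H$ with $N$ particles.

We call $(J,\mu)$ a *Mott point* if $\limsup_L\mathbb P(E_g>\delta)>0$ for some $\delta>0$. The vacuum counts as a Mott state. All other points are *gapless*, meaning that $E_g\to0$ in probability.

Adding $\lambda$ to every $\epsilon_x$ changes $E_N-E_{N'}$ by $(N-N')\lambda$, so $E_g>0$ almost surely on a fixed torus. The ground state is then unique by the Perron-Frobenius theorem, and $G$, $\gamma$ and $\Upsilon_L$ converge to their ground-state values as $T\to0$. We therefore prove our estimates uniformly for $0<T\le U$, and they pass to $T=0$.

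Constants $c,C>0$ may change from line to line. In this section they depend only on $d$, $U$, $f$ and a fixed bounded range of $(J,\mu)$, unless stated otherwise.

**Lemma 1.** *If $h$ is real symmetric and $\sum_y|h_{xy}|\le\Omega$ for all $x$, then $\langle n_x\rangle\le\bar n:=2+\Omega/U$ and $|\mathcal G(x,y;t)|\le\bar n+1$.*

*Proof.* The function $\mathcal G(x,x;t)$ is convex in $t$, with end values $\langle n_x\rangle+1$ and $\langle n_x\rangle$. Its slope at $t=\beta$ is therefore at least $-T$:

$$
-T\le\langle b_x^\dagger[H,b_x]\rangle=-\sum_yh_{xy}\langle b_x^\dagger b_y\rangle-U\langle n_x(n_x-1)\rangle .
$$

At a site of maximal mean occupation $\nu$ this gives $U\nu(\nu-1)\le\Omega\nu+T$, so $\nu\le\bar n$. Convexity and the Cauchy-Schwarz inequality give the second claim. ∎

We choose $\Omega$ to cover our parameter range, with room to increase $\mu$ by $U$.

### 2.2 A many-body resolvent inequality

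Free bosons have $G=h^{-1}$, so two free systems are related by $G-G'=G'(h'-h)G$. With repulsion, this identity survives as an inequality. Absolute values of matrices, and inequalities involving them, are understood entry by entry.

**Theorem 1.** *Let $h$ and $h'$ be real matrices on $\Lambda$ with nonpositive off-diagonal entries, not necessarily symmetric. For the same $U$ and $\beta$, their Green functions are nonnegative and satisfy*

$$
|\mathcal G(x,y;t)-\mathcal G'(x,y;t)|\le\sum_{u,v}\int_0^\beta\mathcal G'(x,u;t-s)\,|h-h'|_{uv}\,\mathcal G(v,y;s)\,ds. \tag{3}
$$

*Proof. Step 1: permanents.* Let $A$ be a nonnegative matrix with $\operatorname{per}A>0$. Let $p_A(j,i)$ be the permanent of $A$ without column $j$ and row $i$, and put $A^*(j,i)=p_A(j,i)/\operatorname{per}A$. This is the permanental inverse of Laddha and Pittu (2025). We claim that

$$
|A^*-A'^*|\le A'^*\,|A-A'|\,A^*. \tag{4}
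$$

A term of $p_A(j,i)\operatorname{per}A'$ is a pair of matchings between rows and columns. The red matching has weights $A$ and misses column $j$ and row $i$. The blue matching has weights $A'$ and is perfect. Their union consists of cycles, doubled edges and one alternating path $e_1,\dots,e_k$ from $j$ to $i$, whose end edges are blue. Exchanging the colors on this path is a bijection onto the terms of $p_{A'}(j,i)\operatorname{per}A$.

Perform the exchange one edge at a time. By telescoping, the weight changes by at most $\sum_l|A-A'|_{e_l}w_l$. Here $w_l$ is the weight of the configuration in which $e_1,\dots,e_{l-1}$ are recolored and $e_l$ is removed.

Suppose $e_l$ joins row $r$ to column $c$. For either parity of $l$, the blue edges of this configuration form a matching missing exactly column $j$ and row $r$. The red edges form one missing exactly column $c$ and row $i$. Thus $w_l$ is a term of $p_{A'}(j,r)\,p_A(c,i)$.

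For given $(r,c)$, each such term arises at most once. Indeed, restoring the edge $(r,c)$ recovers the uncolored union, hence the path, the index $l$ and the original colors. Summing and dividing by $\operatorname{per}A\operatorname{per}A'$ proves (4).

*Step 2: bosons as a permanent.* We generate the repulsion by exclusion among many copies of a site, in the spirit of the block construction of Simon and Griffiths (1973). Put $\tau=\beta/P$ and $M=\lceil1/(\tau U)\rceil$, with $P$ so large that $1-\tau h$ has nonnegative entries. Consider triples $(x,s,a)$ made of a site, a time $s$ modulo $P$ and a slot $a\in\{1,\dots,M\}$. Let $A=1+\mathcal K$, where the only nonzero entries of $\mathcal K$ are

$$
\mathcal K\big((x,s+1,a),(y,s,a')\big)=(1-\tau h)_{xy}/M .
$$

Expanding in the identity matrix gives sums over sets $S$ of occupied triples:

$$
\operatorname{per}A=\sum_S\operatorname{per}\mathcal K[S,S],\qquad p_A(X,Y)=\sum_{S\ni X,Y}\operatorname{per}\mathcal K[S\setminus Y,\,S\setminus X].
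$$

Each term factorizes over the time steps. Let $\Gamma$ act as $(1-\tau h)^{\otimes N}$ on $N$ bosons, and write $n!=\prod_xn_x!$. A step from occupation numbers $n$ to $n'$ contributes $M^{-N}\sqrt{n!\,n'!}\,\langle n'|\Gamma|n\rangle$. The slots at one time can be filled in $\prod_x\binom M{n_x}$ ways. The factors belonging to one time therefore combine into the diagonal operator

$$
W(n)=\prod_x\prod_{j=0}^{n_x-1}\Big(1-\frac jM\Big).
$$

In $p_A(X,Y)$, summing over the slot of $Y=(y,0,a')$ gives a factor $n_y$, while the missing incoming particle gives $n_y^{-1/2}$. Their product is the matrix element of $b_y^\dagger$. Likewise $X$ produces $b_x$, including when $X$ and $Y$ have the same time or coincide. There is also one factor $1/M$ fewer. Hence, for $0\le r<P$,

$$
\mathcal G_\tau(x,y;r):=\frac1M\sum_{a,a'}A^*\big((x,r,a),(y,0,a')\big)
=\frac{\operatorname{Tr}[(\Gamma W)^{P-r-1}\Gamma\, b_x\,(W\Gamma)^rW\,b_y^\dagger]}{\operatorname{Tr}(W\Gamma)^P}. \tag{5}
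$$

Summing (4) over slots gives the matrix inequality

$$
|\mathcal G_\tau(r)-\mathcal G'_\tau(r)|\le\tau\sum_s\mathcal G'_\tau(r-s-1)\,|h-h'|\,\mathcal G_\tau(s).
$$

*Step 3: continuous time.* Each $N$-particle sector is finite dimensional, and on it $W\Gamma=1-\tau H+O(\tau^2)$. Moreover,

$$
\|\Gamma\|\le e^{\tau\|h\|N},\qquad 0\le W\le e^{-(N^2/|\Lambda|-N)/(2M)} .
$$

The sector thus contributes at most $e^{C(N+1)-cN^2}$ to either trace in (5), with constants depending on $\Lambda$, $h$ and $\beta$ but not on small $\tau$ or on $r$. By dominated convergence, $\mathcal G_\tau(r)-\mathcal G(r\tau)\to0$ uniformly in $r$. This gives $\mathcal G\ge0$, and the Riemann sums converge to (3). ∎

Integrating (3) over time gives

$$
|G-G'|\le G'\,|h-h'|\,G. \tag{6}
$$

For symmetric $h$, setting $t=0$ and using Lemma 1 gives

$$
|\gamma(x,y)-\gamma'(x,y)|\le(\bar n+1)\sum_{u,v}G'(x,u)\,|h-h'|_{uv}. \tag{7}
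$$

These bounds also compare systems on overlapping sets $\Lambda$ and $\Lambda'$. Extending both matrices by zero only adds isolated sites. For $x\in\Lambda\cap\Lambda'$ and $y\in\Lambda$, the sums then run over $u\in\Lambda'$ and $v\in\Lambda$.

### 2.3 Gaps and resonances

Two standard estimates of one-particle theory now have many-body versions. The first follows Combes and Thomas (1973).

**Lemma 2.** *On a torus, if $\|G\|\le K$ and $a>0$ satisfies $4dJK(e^a-1)\le1$, then $G(x,y)\le2Ke^{-a|x-y|}$. Moreover, at $T=0$ one has $\|G\|\le C_0/E_g^2$, where $C_0=\Omega+2U\bar n$.*

*Proof.* Fix $y$ and put $\varphi(x)=a|x-y|$. Conjugating $H$ by $\exp\sum_x\varphi(x)n_x$ shows that $h^a=e^\varphi he^{-\varphi}$ has Green function $G^a=e^\varphi Ge^{-\varphi}$. Since all entries are nonnegative, (6) implies

$$
\|G^a\|\le K+2dJK(e^a-1)\|G^a\|.
$$

Hence $\|G^a\|\le2K$, which proves the first claim.

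For the second, let $b=\sum_x\phi_xb_x$ with $\phi$ real and normalized, and let $E$ be the ground-state energy. On the two neighboring particle sectors, $(H-E)^{-1}\le(H-E)/E_g^2$. Therefore

$$
\langle\phi,G\phi\rangle=\langle b(H-E)^{-1}b^\dagger\rangle+\langle b^\dagger(H-E)^{-1}b\rangle\le\frac{\langle[b,[H,b^\dagger]]\rangle}{E_g^2}.
$$

The numerator equals $\langle\phi,h\phi\rangle+2U\sum_x\phi_x^2\langle n_x\rangle\le C_0$. ∎

The second estimate is of the type introduced by Wegner (1981). Its volume factor is polynomial, although the number of many-body levels grows exponentially.

**Lemma 3.** *Uniformly in temperature, $\mathbb P(\max_{x,y}G(x,y)>t)\le C|\Lambda|^4/t$.*

*Proof.* Let $Z_N=e^{-\beta F_N}$ be the contribution of the $N$-particle sector to $Z$, and put $p_N=Z_N/Z$. By Hölder's inequality for traces, this sector contributes at most $(N+1)p_N^{1-s/\beta}p_{N+1}^{s/\beta}$ to $\mathcal G(x,y;s)$. Integration gives

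$$
G(x,y)\le\sum_{N\ge0}(N+1)\frac{p_N-p_{N+1}}{D_N},\qquad D_N=F_{N+1}-F_N. \tag{8}
$$

Adding $\lambda$ to every $\epsilon_x$ adds $\lambda$ to $D_N$, and it changes the probability of any event by at most $V|\Lambda||\lambda|$. So $D_N$ lies in a given interval of length $\eta$ with probability at most $V|\Lambda|\eta$.

Outside an event of probability $4V|\Lambda|\eta$, we thus have $|D_N|\ge\eta/(N+1)^2$ for every $N$. Then (8) gives $G(x,y)\le2\langle(N+1)^3\rangle/\eta$. Finally, Lemma 1 implies

$$
\langle e^{N/|\Lambda|}\rangle=Z(\mu+T/|\Lambda|)/Z(\mu)\le e^{\bar n},
$$

so $\langle(N+1)^3\rangle\le C|\Lambda|^3$. Choosing $\eta$ proportional to $|\Lambda|^3/t$ completes the proof. ∎

### 2.4 A finite-size criterion

Let $B$ be the cube of radius $1\le\ell<L$ centered at $x\in\mathbb T_L$. Cut it out and close it periodically. Its coupling to the exterior is measured by

$$
q_\ell(x)=2dJ\sum_{|u-x|=\ell}G_B(x,u). \tag{9}
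$$

This number depends only on the disorder inside $B$. We write $q_\ell$ when the center does not matter. At most $2d$ bonds change at each boundary site, so (6) and (7) give

$$
G_L(x,y)\le q_\ell(x)\max_{|v-x|\le\ell+1}G_L(v,y)\qquad(y\notin B), \tag{10}
$$

$$
|\gamma_L(x,y)-\gamma_B(x,y)|\le(\bar n+1)\,q_\ell(x), \tag{11}
$$

where $\gamma_B(x,y)=0$ for $y\notin B$.

We call $(J,\mu)$ *localized* if there are $m,T_0>0$ and constants $C_\xi$ such that

$$
\mathbb P(q_\ell>e^{-m\ell})\le C_\xi\,\ell^{-\xi}\qquad\text{for all }\ell\ge1,\ \xi>0,\ 0\le T\le T_0. \tag{12}
$$

A *Bose glass* is a point that is both localized and gapless. The next statement shows that this definition implies the usual physical properties.

**Proposition 1.** *At a localized point, the following hold for $0\le T\le T_0$.*

1. *Almost surely $\gamma_L$ has an infinite-volume limit, and $\gamma(x,y)\le C_xe^{-m|x-y|}$ with finite random constants $C_x$.*
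2. *For every $\delta>0$, the largest eigenvalue of $\gamma_L$ is at most $L^\delta$ with probability tending to one. No mode is macroscopically occupied.*
3. *With probability tending to one, $|\Upsilon_L|\le e^{-mL/2}$.*
4. *The density $\mathbb E\langle n_0\rangle_L$ converges to a limit $\rho(\mu)$ faster than any power of $1/L$. At $T=0$, $\rho$ is strictly increasing on every $\mu$-interval of Bose glass points.*

*Proof.* By the Borel-Cantelli lemma, almost surely $q_\ell(x)\le e^{-m\ell}$ for all large $\ell$. Then (11) shows that $\gamma_L(x,y)$ is a Cauchy sequence, and the choice $\ell=|x-y|-1$ gives item 1.

For item 2, assume $\delta<1$ and take $\ell=\lceil L^{\delta/(2d)}\rceil$. With probability tending to one, $q_\ell(x)\le e^{-m\ell}$ for all $x$. Every row sum of $\gamma_L$ is then at most $C\ell^d+CL^de^{-m\ell}$.

For item 3, consider two cuts of the torus. The first lies between the layers $x_1=L$ and $x_1=-L$, and the second between $x_1=0$ and $x_1=1$. Multiply the forward and backward hopping across cut $j$ by $e^{s_j}$ and $e^{-s_j}$. By a similarity transformation, $F$ depends only on $s_1+s_2$, which is an imaginary twist. Hence $F''(0)=-\partial_{s_1}\partial_{s_2}F$ at $s_1=s_2=0$.

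Now $\partial_{s_2}F$ is a sum of terms $\pm J\gamma(x,y)$ over the bonds of the second cut. Dividing (3) by $s_1$ and letting $s_1\to0$ gives $|\partial_{s_1}\gamma(x,y)|\le C\sum_uG_L(x,u)$, with $u$ on the first cut. By (10),

$$
|\Upsilon_L|\le CL^d\max_{|x-u|\ge L-1}G_L(x,u)\le CL^d\,\max_xq_{L-2}(x)\,\max_{v,u}G_L(v,u).
$$

Item 3 follows from (12) and Lemma 3.

For item 4, (11) shows that the mean densities at radii $L>\ell$ differ by at most $C\,\mathbb E\min(1,q_\ell)$. This gives the convergence. Suppose that $\rho(\mu_1)=\rho(\mu_2)$ at $T=0$ for two localized points $\mu_1<\mu_2$. The difference of their ground-state particle numbers is a nonnegative integer whose mean tends to zero, so it vanishes with probability tending to one. On that event $E_g\ge(\mu_2-\mu_1)/2$ at the midpoint, which is therefore a Mott point. ∎

It suffices to check localization at one length scale. The proof is a fixed-energy multiscale analysis (Fröhlich and Spencer, 1983; von Dreifus and Klein, 1989).

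**Proposition 2.** *There is a length $\ell_*$, uniform on bounded parameter ranges, with the following property. Suppose that for some $\ell_0\ge\ell_*$ and all $0<T\le T_0\le U$,*

$$
\mathbb P\big(q_{\ell_0}>e^{-\ell_0^{1/4}}\big)\le\ell_0^{-7d}. \tag{13}
$$

*Then (12) holds, with $m$ and $C_\xi$ determined by $\ell_0$ and the parameter range.*

*Proof.* Call a cube of radius $\ell$ bad if $q_\ell(x)>e^{-m\ell}$, and let $L\ge\ell^{3/2}/2$. Suppose that $\mathbb T_L$ contains no two disjoint bad cubes and that $\max G_L\le e^{L^{1/3}}$.

If $|x-y|>2\ell$, the cubes at $x$ and $y$ are disjoint, so one of them is good. Since $G_L$ is symmetric, we may apply (10) at that point. This gains a factor $e^{-m\ell}$ and reduces the distance by at most $\ell+1$. Iterating,

$$
G_L(x,y)\le\exp\Big[L^{1/3}-\frac{m\ell}{\ell+1}\big(|x-y|-2\ell\big)\Big].
$$

For large $\ell$ this gives $q_L\le e^{-m'L}$ with $m'=m(1-5\ell^{-1/2})-4/\ell$. Disjoint cubes are independent, so Lemma 3 yields

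$$
\mathbb P(q_L>e^{-m'L})\le(2L+1)^{2d}\,\mathbb P(q_\ell>e^{-m\ell})^2+CL^{4d}e^{-L^{1/3}}. \tag{14}
$$

Iterate along $\ell_{k+1}=\lfloor\ell_k^{3/2}\rfloor$, starting from $m_0=\ell_0^{-3/4}$. For large $\ell_0$ the total loss of decay rate is $O(1/\ell_0)$, so every $m_k\ge m_0/2$.

We claim that the probability of a bad cube at step $k$ is at most $\ell_k^{-\xi_k}$, where $\xi_k=(7+k/4)d$. Assume this at step $k$. Since $4\xi_k/3-2d\ge\xi_{k+1}+d/12$, the first term of (14) is at most $C\ell_{k+1}^{-\xi_{k+1}-d/12}$. The second is at most $\frac12\ell_{k+1}^{-\xi_{k+1}}$, because $k\le C\log\log\ell_{k+1}$. This closes the induction for large $\ell_0$.

Finally, for $\ell_{k+1}\le L\le\ell_{k+2}$, use (14) with $\ell=\ell_k$. Its first term is at most $CL^{2d-8\xi_k/9}$. As $\xi_k\to\infty$, this proves (12) with $m=m_0/2$. ∎

### 2.5 Rare regions

A large random sample contains approximate copies of every finite pattern of disorder. This is the idea behind the arguments of Fisher et al. (1989) and Pollet et al. (2009). Theorem 1 turns it into an estimate.

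**Lemma 4.** *For $K\ge2$ there are $R\le CK\log K$ and $\sigma>0$ with the following property. Let $h$ and $h'$ be lattice models at the same $T>0$, on tori of radii larger than $R$, and let $\|G'\|\le K$. Suppose that every cube of radius $R$ in the first torus has a copy in the second on which the entries of $h$ and $h'$ differ by at most $\sigma$. Then $G(x,y)\le4Ke^{-c|x-y|/K}$.*

*Proof.* Lemma 2 applies to $G'$ with $a=c/K\le1$. Fix $y$, and let $x$ attain the maximum $w$ of $G(x,y)e^{a|x-y|/2}$. Identify the cube centered at $x$ with its copy. Then (6) gives $w\le2K+\vartheta w$, where

$$
\vartheta=\sum_{u,v}G'(x,u)\,|h-h'|_{uv}\,e^{a|x-v|/2}\le CK\big(\sigma a^{-d}+R^de^{-aR/2}\big).
$$

The first term comes from entries inside the cube. The second comes from bonds leaving it in either torus. Taking $\sigma$ a small multiple of $K^{-d-1}$ and $R$ a large multiple of $K\log K$ makes $\vartheta\le1/2$. ∎

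**Proposition 3.** *At a Mott point, on every sufficiently large torus, the ground-state particle number is the same for all potentials $\epsilon\in I^{\mathbb T_L}$.*

*Proof.* Take $\delta$ from the definition of a Mott point, put $K=\max(2,2C_0/\delta^2)$, and take $R,\sigma$ from Lemma 4. Cover the potentials on a cube of radius $R$ by finitely many products of intervals of length at most $\sigma$, each of positive probability. With probability tending to one, a large torus contains a pattern from each of these sets.

There is therefore a sample that contains all these patterns and also has $E_g>\delta$. By Lemma 2, it satisfies $\|G'\|\le K$ at low temperature. Lemma 4 then gives $G(x,y)\le4K$ for every potential on every torus of radius larger than $R$.

Applying (7) to a change of $\mu$, we obtain

$$
\beta\operatorname{Var}N=\partial_\mu\langle N\rangle\le(\bar n+1)\sum_{x,u}G(x,u).
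$$

The right side stays bounded as $\beta\to\infty$, so two sectors never share the ground-state energy. The ground-state particle number is thus locally constant on the connected set $I^{\mathbb T_L}$. ∎

## 3 Dilute regime

At low density, the particles are expected to collect in rare wells of the potential. This is the picture of the Lifshitz glass and of the fragmented condensate (Lugan et al., 2007; Falco et al., 2009). We now show that the exact lattice ground state is a glass in this regime, however weak the disorder. Let $\mu_0=-2dJ-\Delta/2$ be the bottom of the one-particle spectrum.

**Theorem 2.** *For any $d\ge1$ and any $J,U,\Delta>0$ there is $\delta>0$ such that every $\mu\in(\mu_0,\mu_0+\delta)$ is a Bose glass point. At $T=0$ the density increases continuously and strictly from zero on this interval. Thus the gas is a Bose glass at every sufficiently small positive density.*

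*Proof.* Constants may now depend on $J$. We first bound the interacting Green function by the free one. Suppose that the lowest eigenvalue $e_0$ of $h$ is positive, and take $h'=\lambda\mathbb 1$ with $\lambda>\|h\|$. For one of these isolated sites $D_N=UN+\lambda$, so (8) gives $G'(x,x)\le1/\lambda$. Since $|h-h'|=\lambda-h$, Eq. (6) yields

$$
\|G\|\le\lambda^{-1}+(1-e_0/\lambda)\|G\|,\qquad\text{that is,}\qquad\|G\|\le1/e_0 .
$$

Next we bound $e_0$ on $\mathbb T_\ell$ by the usual Lifshitz-tail argument (see Simon, 1985). Write $h+\mu-\mu_0=-J\nabla^2+v$, where $v_x=\epsilon_x+\Delta/2\ge0$. Choose $v_*>0$ with $\mathbb P(v_x\ge v_*)\ge3/4$. Divide the torus into boxes with sides between $r$ and $2r$, where $r=\lceil\ell^{1/5}\rceil$.

By Hoeffding's inequality, outside an event of probability $C\ell^de^{-r^d/8}$, the set $S=\{v_x\ge v_*\}$ fills at least half of every box. For a function $\phi$ with mean $\bar\phi$ on such a box, the Poincaré inequality gives

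$$
\|\phi\|^2\le5\|\phi-\bar\phi\|^2+4\|\phi\,1_S\|^2\le Cr^2\big(J\|\nabla\phi\|^2+\langle\phi,v\phi\rangle\big).
$$

Summing over boxes, $e_0\ge c\ell^{-2/5}-(\mu-\mu_0)$.

Fix a large $\ell$ and put $\delta=\ell^{-1/2}<\Delta$. For $\mu_0\le\mu\le\mu_0+\delta$ we get $\|G\|\le\ell^{1/2}$ on this event. Lemma 2 then gives $q_\ell\le C\ell^{d+1/2}e^{-c\sqrt\ell}$. Hence (13) holds, and the whole interval is localized with uniform constants.

For $\mu$ inside the interval, the constant potential $\Delta/2$ has the vacuum as its ground state. The constant potential $-\Delta/2$ does not, because it has $E_1<0$. By Proposition 3, the point is gapless.

Finally, $\mathbb E\langle n_0\rangle_L$ is continuous in $\mu$, since changing $\mu$ translates the disorder distribution. It converges uniformly to $\rho$, and at $T=0$ it vanishes at $\mu_0$. Strict increase follows from Proposition 1. ∎

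## 4 Strongly interacting regime

In a deep lattice the natural starting point is the isolated site, whose Green function we denote by $g(\epsilon)$. If its ground state has $n$ particles, then at $T=0$

$$
g(\epsilon)=\frac{n+1}{Un+\epsilon-\mu}+\frac{n}{\mu-\epsilon-U(n-1)} .
$$

When $2dJ\sup_Ig<1$, Eq. (6) with $h'$ the diagonal part of $h$ bounds $G$ at low temperature, for all potentials and all nearby $\mu$. The variance argument of Proposition 3 excludes level crossings there, so $(J,\mu)$ is a Mott point. Thus Mott lobes of every integer filling exist for $\Delta<U$. For earlier proofs of Mott lobes in the clean model, see Fernández et al. (2006).

The difficulty lies between the lobes. There a positive fraction of the sites is close to a resonance $\mu-\epsilon_x=kU$, and $g$ is unbounded.

### 4.1 Bose glass at small hopping

**Theorem 3.** *For any $d\ge1$, any $U,\Delta>0$ and any bounded range of $\mu$, all points with sufficiently small $J$ are localized, with $T_0=U$.*

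*If moreover $|\mu-kU|<\Delta/2$ for some integer $k\ge0$, then $(J,\mu)$ is a Bose glass for all sufficiently small $J$. Its compressibility is bounded below: there is $\kappa>0$ such that*

$$
\rho(\mu_2)-\rho(\mu_1)\ge\kappa\,(\mu_2-\mu_1)
$$

*for all $\mu_1<\mu_2$ near $\mu$ and all $0\le T\le U$.*

For $\Delta>U$, every $\mu>-\Delta/2$ satisfies the condition. The Bose glass then replaces the Mott lobes at small hopping.

*Proof.* For one site, (8) gives $g(\epsilon)\le(2\bar n+1)/\min_{k\ge0}|\mu-\epsilon-kU|$, so $\mathbb P(g>t)\le C/t$. Fix $\ell\ge\ell_*$ and let $K$ be a large multiple of $\ell^{8d}$. With probability at least $1-\ell^{-7d}$, all sites of $\mathbb T_\ell$ have $g\le K$.

On this event, comparison with the diagonal part of $h$ gives $\|G\|\le K+2dJK\|G\|$. For small $J$ it follows that $\|G\|\le2K$ and $q_\ell\le CJ\ell^dK$. Thus (13) holds for all small $J$, and the constants in (12) do not depend on $J$.

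For the compressibility, work at $T>0$ on $\mathbb T_L$ and write

$$
\partial_\mu\mathbb E\langle n_0\rangle=\sum_y\chi_y,\qquad\chi_y=-\mathbb E\,\frac{\partial\langle n_0\rangle}{\partial\epsilon_y}.
$$

For $y\ne0$ we may subtract from $\langle n_0\rangle$ its value in any subsystem not containing $y$. We then integrate by parts in $\epsilon_y$ and use (7). Choosing the isolated site gives

$$
|\chi_y|\le V(\bar n+1)\,\mathbb E\min(1,2dJg)\le C\sqrt J .
$$

For $|y|\ge2$, choosing the cube of radius $|y|-1$ gives

$$
|\chi_y|\le V(\bar n+1)\,\mathbb E\min(1,q_{|y|-1})\le C|y|^{-2d-2}.
$$

Taking the geometric mean of the two bounds yields $\sum_{y\ne0}|\chi_y|\le CJ^{1/4}$.

For $y=0$, choose nonresonant energies $a_1<\mu-kU<a_2$ in the interior of $I$. Let $f_*>0$ be a lower bound for $f$ between them. By convexity of $\log Z$, $\langle n_0\rangle$ decreases with $\epsilon_0$, so

$$
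\chi_0\ge f_*\,\mathbb E\big[\langle n_0\rangle_{\epsilon_0=a_1}-\langle n_0\rangle_{\epsilon_0=a_2}\big].
$$

For an isolated site the bracket is positive at $T>0$ and at least one at $T=0$. By continuity it has a positive lower bound for $0\le T\le U$ and for nearby chemical potentials. By (7), the hopping changes it by $O(J)$, whatever the other energies are.

Hence $\sum_y\chi_y\ge\kappa>0$ for small $J$, uniformly in $L$ and $T$. Integrating over $\mu$ and taking limits proves the inequality. The same comparison shows that the constant potentials $a_1$ and $a_2$ have different ground-state particle numbers. By Proposition 3, the point is gapless. ∎

### 4.2 Bose glass around the Mott lobes

Near the tip of a lobe there is no small parameter. We use instead the gap of the Mott state itself. We say that the disorder has *soft edges* if

$$
\mathbb P\big(|\epsilon_x|>\Delta/2-\eta\big)=O(\eta^{25d})\qquad(\eta\to0).
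$$

The exponent is not optimized. The condition holds whenever $f$ is infinitely differentiable on the real line, and such densities approximate the box distribution arbitrarily well in $L^1$. Conditions of this kind are familiar from one-particle localization at band edges (Kirsch et al., 1998).

**Theorem 4.** *Let $d\ge1$ and $U,\Delta>0$, and assume soft edges. For every bounded range of $(J,\mu)$ there is $r_0>0$ such that all points within distance $r_0$ of a Mott point in that range are localized.*

*Consequently, every continuous path from a Mott point to a ground state with nonzero stiffness or nonzero condensate fraction passes through an interval of Bose glass points.*

*Proof.* Enlarge the parameter range slightly. Fix a large $\ell$ and put

$$
\eta=\ell^{-1/3},\qquad I_\eta=[-\Delta/2+\eta,\ \Delta/2-\eta],\qquad K=2C_0\,\ell^{2/3}.
$$

Take $R$ and $\sigma$ from Lemma 4. For large $\ell$ we have $R<\ell$. None of these choices depends on the Mott point or on its gap.

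At a given Mott point, choose a torus large enough for Proposition 3. Enlarging it if necessary, give it an $I_\eta$-valued potential that reproduces, to within $\sigma/2$, every $I_\eta$-valued pattern on a cube of radius $R$.

Shifting this potential by $\pm\eta$ keeps it in $I$. By Proposition 3, the shift does not change the ground-state particle number $N$. Therefore $E_{N'}-E_N\ge\eta|N'-N|$ for all $N'$, so this sample has $E_g\ge\eta$. By Lemma 2, it satisfies $\|G'\|\le K$ below some temperature $T_0>0$.

Now take any parameters within $r_0=\sigma/2$ of the Mott point, and any $I_\eta$-valued potential on $\mathbb T_\ell$. Lemma 4 applies with our sample as reference, and gives

$$
q_\ell\le C\ell^{d+2/3}e^{-c\ell^{1/3}}\le e^{-\ell^{1/4}} .
$$

The probability that some site of $\mathbb T_\ell$ has its energy outside $I_\eta$ is at most $C\ell^{d-25d/3}\le\ell^{-7d}$. Thus (13) holds and the point is localized.

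By Proposition 1, the endpoint of the path is not localized, so it lies at distance at least $r_0$ from the Mott points of the path. Just after the supremum of the times at which the path is at a Mott point, it is both gapless and localized. ∎

## 5 Conclusions

The Green function of repulsive lattice bosons obeys the resolvent identity in the form of an inequality. This makes multiscale analysis available for an interacting ground state at positive density. We have used it to establish, in every dimension, a phase with exponentially decaying coherence, no condensate, no stiffness, no charge gap and a strictly increasing density.

Several questions remain open. Theorems 2 and 3 cover the box distribution, but Theorem 4 does not, and removing the soft-edge condition by this method would need a many-body Lifshitz-tail estimate at the Mott boundary. We have not proved that a superfluid phase exists, and our thresholds are far from experimental values. The results concern equilibrium and the charge gap, not transport or the neutral excitations probed by lattice modulation. Finally, Theorem 1 holds for any potential, but the probabilistic estimates use independent site energies. Extending them to speckle patterns and bichromatic lattices is a natural next step.
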